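\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\Per}{\operatorname{Per}_s}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\dist}{\operatorname{dist}}

\title{Minimizing cones for the $s$-perimeter with many sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $s\in(0,1)$ and $2\le k\le c(s)\sqrt n$, we construct a cone that minimizes the $s$-perimeter in $\R^n$ and whose boundary consists of $k$ sheets meeting only at the vertex. The area density of these cones reaches the order $\sqrt n$. We prove that this order is optimal among stable cones with an isolated singularity, with a constant that stays bounded as $s\searrow0$. We also obtain entire minimizers whose boundary has arbitrarily many connected components.
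\end{abstract}

\maketitle

\section{Introduction}

Let $s\in(0,1)$ and let $\Omega\subset\R^n$ be bounded and open. Following \cite{CRS}, we define the $s$-perimeter of a measurable set $E$ in $\Omega$ by
\[
\Per(E;\Omega):=\frac12\iint_{\R^{2n}\setminus(\Omega^c\times\Omega^c)}
\frac{|\chi_E(x)-\chi_E(x')|}{|x-x'|^{n+s}}\,dx\,dx'.
\]
We call $E$ a \emph{minimizer in $\Omega$} if it has the least $s$-perimeter among the sets that agree with it outside $\Omega$. It is an \emph{entire minimizer} if this holds for every $\Omega$. Entire minimizers that are cones describe the singularities of general minimizers.

Dipierro, Figalli, Palatucci and Valdinoci \cite{DFPV} computed the limit of $s\Per$ as $s\searrow0$. Suppose that $\Omega$ is smooth, that $E$ has finite $s_0$-perimeter for some $s_0$, and that outside $\Omega$ it agrees with a cone filling a fraction $\theta$ of the sphere. Their formula is then
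\[
\lim_{s\searrow0}s\Per(E;\Omega)=\HH^{n-1}(S^{n-1})\big((1-\theta)|E\cap\Omega|+\theta|\Omega\setminus E|\big).
\]
For $\theta=1/2$ the limit does not depend on $E\cap\Omega$, so additional interfaces cost nothing at leading order. This suggests asking how complicated a nonlocal minimizer can be, and whether it obeys the restrictions known for the classical perimeter. In the classical theory, the boundary of an entire minimizer is connected \cite{BG}, and so is the link of a minimal cone in $\R^n$, $n\ge3$, with an isolated singularity \cite{Fr}.

Minimizing cones are flat for $n=2$ \cite{SV}, for $n=3$ and small $s$ \cite{Ts}, and for $n\le7$ and $s$ close to $1$ \cite{CV}. Singular minimizers have been found only recently. Palatucci \cite{Pal} proved that a Lawson cone in $\R^3\times\R^4$ minimizes for small $s$. The Simons cone in $\R^8$ was treated by Novaga and Paolini \cite{NP} for $s$ close to $1$, and by del Pino and Wei \cite{dPW} for all $s$. These examples are quadratic cones with connected link.

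The stationary Lawson cones of D\'avila, del Pino and Wei \cite{DDW} also include a cone with two sheets. Gui, Qian, Wei and Zhao \cite{GQWZ} determined the stability of all Lawson cones, and announced minimality results for the critical ones in $\R^7$. For stable surfaces with several components, see \cite{DDSV}.

We show that both classical connectedness theorems fail for every $s$. In high dimension there are minimizing cones with any prescribed number of sheets, and entire minimizers with as many boundary components as we wish. We also determine the largest possible area density of a minimizing cone with an isolated singularity: its order is $\sqrt n$. For the classical perimeter, comparison with a ball gives an upper bound of the same order, but we know of no classical cones that attain it.

The construction compares two lengths. By \emph{maximizing} an energy among cones with $k$ sheets, we obtain a stationary cone whose sheets are at angular distance at least $c/(k\sqrt n)$. We then show that a separation of order $1/n$ is enough to calibrate the cone. This second step is modelled on Lawlor's criterion for area-minimizing cones \cite{Law}, and it uses the calibrations by level sets of Cabr\'e \cite{Cab} and Pagliari \cite{Pag}. The pairing of reciprocal radii appears in \cite{DDW,Pal}, and Gaussian representations of the curvature are used in \cite{dPW}. The upper bound on the density is a version, with sharp dependence on $n$, of the area estimate of Cinti, Serra and Valdinoci \cite{CSV} in the case of cones. It uses the Hardy test function, as in \cite{DDW,CCS}.

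Our results do not decide whether singular minimizers exist in dimensions $4$, $5$ and $6$ for small $s$. Moreover, the constant in our construction depends on $s$. Only the upper bound is proved uniformly as $s\searrow0$.

Section~\ref{sec:list} lists the statements, and Section~\ref{sec:proofs} contains their proofs.

\section{List of the main results}\label{sec:list}

We set $m:=n-1$, write $x=(y,z)\in\R^m\times\R$, and let $\xi(x):=z/|y|\in[-\infty,\infty]$ be the slope of $x\ne0$. Given $a=(a_1,\dots,a_k)$ with $a_1\le\dots\le a_k$, we define
\[
\sigma_a(x):=\prod_{i=1}^k\sgn(\xi(x)-a_i),\qquad E_a:=\{x\ne0:\ \sigma_a(x)=1\}.
\]
If the $a_i$ are distinct, $\partial E_a$ is the union of the $k$ sheets $\{z=a_i|y|\}$, and its link consists of $k$ disjoint round spheres.

For a cone $E$ whose boundary is smooth outside the origin, the \emph{area density} is
\[
\Theta(E):=\frac{\HH^{n-2}(\partial E\cap S^{n-1})}{\HH^{n-2}(S^{n-2})}.
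\]
Such a cone is \emph{stationary} if its nonlocal mean curvature
\[
H_s(x):=\mathrm{p.v.}\int_{\R^n}\frac{\chi_{E^c}(x')-\chi_E(x')}{|x-x'|^{n+s}}\,dx'
\]
vanishes on $\Sigma:=\partial E\setminus\{0\}$. Our main result is the following.

\begin{theorem}\label{main}
For every $s\in(0,1)$ there is $c=c(s)>0$ with the following property. If $2\le k\le c\sqrt n$, there exist $a_1<\dots<a_k$ such that $E_a$ is an entire minimizer in $\R^n$ and $\Theta(E_a)\ge ck$. In every bounded open set, $E_a$ is the only minimizer with its exterior datum.
\end{theorem}

The theorem follows from two independent facts. The first is a criterion for minimality.

\begin{prop}\label{crit}
There exist $\varepsilon\in(0,1)$ and $\Lambda\ge1$, depending only on $s$, such that the following holds. Let $k\ge2$, and let $E_a$ be stationary, with
\begin{equation}\label{sep}
|a_i|\le\varepsilon\quad\text{and}\quad a_{i+1}-a_i\ge\Lambda/m\qquad\text{for all }i.
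\end{equation}
Then, in every bounded open set, $E_a$ is the unique minimizer with its exterior datum.
\end{prop}

The second provides stationary cones whose sheets are well separated.

\begin{prop}\label{stat}
Let $\varepsilon\in(0,1)$. There exist $m_0=m_0(s,\varepsilon)$ and $c=c(s)>0$ such that, for $m\ge m_0$ and $2\le k\le\sqrt m$, there is a stationary cone $E_a$ with
\[
|a_i|<\varepsilon,\qquad a_{i+1}-a_i\ge\frac{c}{k\sqrt m},\qquad \Theta(E_a)\ge ck.
\]
\end{prop}

We turn to upper bounds. Let $\nu$ be the outer unit normal of a stationary cone. The cone is \emph{stable} if, for every $\phi\in C_c^\infty(\Sigma)$,
\begin{equation}\label{stab}
\iint_{\Sigma\times\Sigma}\frac{(1-\nu(x)\cdot\nu(x'))\,\phi(x)^2}{|x-x'|^{n+s}}
\le\frac12\iint_{\Sigma\times\Sigma}\frac{(\phi(x)-\phi(x'))^2}{|x-x'|^{n+s}},
\end{equation}
where both integrals are taken with respect to surface measure. Minimizing cones that are smooth outside the origin are stationary and stable, by the variation formulas in \cite{DDW,FFMMM}. No symmetry is assumed in the next statement.

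\begin{theorem}\label{area}
There is an absolute constant $C$ such that every stable cone $E\subset\R^n$, $n\ge3$, with boundary smooth outside the origin satisfies
\[
\Theta(E)\le\frac{C\sqrt n}{1-s}.
\]
\end{theorem}

Together, the two theorems identify the growth of the maximal density.

\begin{corollary}\label{sharp}
For $n\ge3$, the supremum of $\Theta(E)$ over the minimizing cones in $\R^n$ that are smooth outside the origin lies between $c(s)\sqrt n$ and $C\sqrt n/(1-s)$.
\end{corollary}

The sheets of $E_a$ all meet at the vertex. Removing the vertex by a perturbation gives entire minimizers with disconnected boundary.

\begin{corollary}\label{entire}
There is $C=C(s)$ such that, if $J\ge2$ and $n\ge CJ^2$, then some entire minimizer in $\R^n$ has a boundary with at least $J$ connected components.
\end{corollary}

\section{Proofs}\label{sec:proofs}

Unless otherwise stated, $c$ and $C$ are positive constants depending only on $s$. In particular, they do not depend on $n$ or $k$.

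\subsection{Auxiliary observations}

Let $Z_t$ be a centered Gaussian vector in $\R^n$ with covariance $t\,\mathrm{Id}$, and let $p_t$ be its density. We denote by $\varphi$ the standard Gaussian density on $\R$, and set $d\omega(t):=t^{-1-s/2}dt$ on $(0,\infty)$. For a suitable $\kappa=\kappa(n,s)>0$,
\begin{equation}\label{heat}
|x|^{-n-s}=\kappa\int_0^\infty p_t(x)\,d\omega(t).
\end{equation}
Suppose that the $a_i$ are distinct, and let $e_1\in\R^m$ be the first coordinate vector. The spherical means of $\sigma_a$ around $(e_1,a_i)$ are $O(r)$ at radius $r$. Hence Fubini's theorem gives $H_s(e_1,a_i)=-\kappa V_i(a)$, where
\[
V_i(a):=\int_0^\infty\E\,\sigma_a\big((e_1,a_i)+Z_t\big)\,d\omega(t).
\]
By symmetry and homogeneity, $E_a$ is stationary if and only if $V_i(a)=0$ for every $i$.

\medskip\noindent\textbf{Observation 1.}
We will use the time variable $\tau=m^2t$, for which $d\omega(t)=m^s\,d\omega(\tau)$. Write $Z_t=(Z_t',N/m)\in\R^m\times\R$, and put
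\[
W:=m\,Z_t'\cdot e_1,\qquad Y:=\frac{|Z_t'|^2}{mt},\qquad R:=|e_1+Z_t'|,\qquad \eta:=m(R-1).
\]
Both $W$ and $N$ are centered Gaussians of variance $\tau$, and $N$ is independent of $Z_t'$. The moments of $Y$ are bounded uniformly in $m$, and $Y\to1$ in probability as $m\to\infty$. We have
\begin{equation}\label{Rsq}
R^2=1+\frac{2W+\tau Y}{m},\qquad 0\le\eta-W\le\frac{\tau Y}{2}.
\end{equation}
Consequently, for every $p\ge1$,
\begin{equation}\label{mom}
\|\eta-W\|_{L^p}\le C_p\tau,\qquad \|\eta\|_{L^p}\le C_p(\sqrt\tau+\tau).
\end{equation}
For fixed $\tau$, we also have $\eta-W\to\tau/2$ in probability as $m\to\infty$. Since $|y|^{-b}$ is superharmonic in $\R^m$ for $0\le b\le m-2$,
\begin{equation}\label{super}
\E R^{-b}\le1\qquad\text{for }0\le b\le m-2.
\end{equation}
Finally, for all $z,b\in\R$,
\begin{equation}\label{slope}
m\big(\xi((e_1,z)+Z_t)-b\big)=\frac{m(z-b)+N-b\eta}{R}.
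\end{equation}

\medskip\noindent\textbf{Observation 2.}
Fix $\alpha\in(s/2,1/2)$, so that $\min\{1,\tau^\alpha\}$ is $\omega$-integrable. Let $\tau\le1$, and let $\ell$ be a centered Gaussian variable of variance at least $c\tau$. Suppose that $|f-\ell|\le Q$ outside an event of probability at most $C\tau$, where $\|Q\|_{L^p}\le C_p\tau$ for all $p$. Then
\begin{equation}\label{small}
|\E\sgn f|\le C\tau^\alpha.
\end{equation}
Indeed, outside the exceptional event, $f$ and $\ell$ have the same sign unless $|\ell|\le\tau^{1/2+\alpha}$ or $Q>\tau^{1/2+\alpha}$. The first of these events has probability $O(\tau^\alpha)$. So does the second, by Markov's inequality with $p$ large.

In particular, let $n$ be fixed and let $u$ be smooth near $x$, with $\nabla u(x)\neq0$. Then $|\E\sgn(u(x+Z_t)-u(x))|\le C\min\{1,t^\alpha\}$. Here $C$ depends on $n$, on a lower bound for $|\nabla u(x)|$, and on a $C^2$ bound for $u$ in a fixed neighborhood of $x$.

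\medskip\noindent\textbf{Observation 3.}
Let $U\subset\R$ be a union of intervals of length $\ell$ whose centers are at mutual distance at least $L$. Then, for $p\ge0$,
\begin{equation}\label{comb}
\P(N\in U,\ |N|\ge p)\le C\ell\,\big(\tau^{-1/2}+L^{-1}\big)\,e^{-p^2/(4\tau)}.
\end{equation}
To see this, note that on $\{|N|\ge p\}$ the density of $N$ is at most $\sqrt2\,e^{-p^2/(4\tau)}f$, where $f$ is the Gaussian density of variance $2\tau$. Since $f$ is unimodal, its sum over any $L$-separated set is at most $2\max f+1/L$. Integrating over translations of the set of centers gives \eqref{comb}.

\medskip\noindent\textbf{Observation 4.}
Let $G$ be a standard Gaussian vector in $\R^n$, independent of $Z_t$. For every $b\in\R$,
\begin{equation}\label{cross}
\P\big(\sgn(\xi(G)-b)\ne\sgn(\xi(G+Z_t)-b)\big)\le\frac{\sqrt t}{\pi}\,(1+b^2)^{-(m-1)/2}.
\end{equation}
This is a case of Ledoux's inequality \cite{Led}, and we recall the argument. Let $G_\vartheta:=G\cos\vartheta+G'\sin\vartheta$, with $G'$ an independent copy of $G$. Then $G_\vartheta$ and $\partial_\vartheta G_\vartheta$ are independent standard Gaussian vectors. For $\vartheta=\arctan\sqrt t$, the pair $(G,G_\vartheta)$ has the law of $(G,(G+Z_t)/\sqrt{1+t})$.

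Let $f(y,z):=z-b|y|$, and let $\chi$ be smooth, bounded and increasing. Differentiating in $\vartheta$, we get
\[
\E|\chi(f(G_\vartheta))-\chi(f(G))|\le\vartheta\sqrt{2/\pi}\,\sqrt{1+b^2}\;\E\chi'(f(G)).
\]
The density of $f(G)$ at $0$ is $(2\pi)^{-1/2}(1+b^2)^{-m/2}$. Letting $\chi$ tend to the Heaviside function proves \eqref{cross}.

\subsection{Proof of Proposition \ref{crit}}

Fix a smooth, concave, nondecreasing function $\Psi_0$ on $[0,\infty)$ that equals the identity on $[0,1/4]$ and is constant on $[1/2,\infty)$. Let $\Psi(v):=\Lambda\Psi_0(v/\Lambda)$. Then
\begin{equation}\label{Psi}
0\le\Psi'(v)/\Psi(v)\le1/v,\qquad |\Psi''(v)|/\Psi(v)\le C/\Lambda^2.
\end{equation}
With $\beta:=m/8$, we define
\[
g(\xi):=\Psi\big(m\dist(\xi,\{a_1,\dots,a_k\})\big)\prod_i\sgn(\xi-a_i),
\qquad u(x):=|y|^\beta g(\xi(x)).
\]
Since $k\ge2$, condition \eqref{sep} gives $\Lambda\le2\varepsilon m$. The function $g$ is smooth, and it is constant on each half-line of $\{|\xi|\ge2\varepsilon\}$. Off the axis $\{y=0\}$, the function $u$ is smooth and has nonvanishing gradient, because $x\cdot\nabla u=\beta u$ and $\partial_zu\ne0$ on the sheets. Moreover, $E_a=\{u>0\}$ up to a null set. For $y\ne0$, set
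\[
I(x):=\int_0^\infty\E\sgn\big(u(x+Z_t)-u(x)\big)\,d\omega(t).
\]
We will prove that, if $\varepsilon$ is small and $\Lambda$ is large,
\begin{equation}\label{sign}
u(x)I(x)>0\qquad\text{whenever }u(x)\ne0.
\end{equation}

\medskip\noindent\textbf{Step 1: \eqref{sign} implies minimality.}
Let $F$ agree with $E:=E_a$ outside a bounded open set $\Omega$. Denote by $K_\delta$, $I_\delta$ and $\operatorname{Per}^\delta$ the kernel, the function $I$ and the perimeter obtained by restricting the integration in $t$ to $t>\delta$. We have
\[
|\chi_F(x)-\chi_F(x')|\ge\sgn(u(x)-u(x'))\,(\chi_F(x)-\chi_F(x')),
\]
with equality almost everywhere when $F=E$. We subtract this equality, integrate against $K_\delta$, and use antisymmetry. The result is
\[
\operatorname{Per}^\delta(F;\Omega)-\operatorname{Per}^\delta(E;\Omega)\ge\kappa\int_\Omega(\chi_E-\chi_F)\,I_\delta\,dx.
\]
For fixed $n$ and $a$, Observation 2 bounds $I_\delta(e_1,z)$ uniformly in $\delta$ and $z$. Indeed, bounded $z$ is covered by compactness, and for large $|z|$ the function $u$ is a fixed multiple of $|y|^\beta$ near $(e_1,z)$. By scaling, $|I_\delta(x)|$ is bounded by a multiple of $|y|^{-s}$, which is locally integrable. Also, $\Per(E;\Omega)<\infty$, since $E$ has locally finite classical perimeter. Letting $\delta\searrow0$ and using \eqref{sign}, we obtain
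\[
\Per(F;\Omega)-\Per(E;\Omega)\ge\kappa\int_{E\triangle F}|I|\,dx.
\]
This proves minimality and uniqueness.

\medskip
It remains to prove \eqref{sign}. If it fails for all choices of $\varepsilon$ and $\Lambda$, there is a sequence of counterexamples with
\[
\varepsilon\to0,\qquad\Lambda\to\infty,\qquad m\ge\Lambda/(2\varepsilon)\to\infty.
\]
We omit the index of the sequence. By homogeneity and rotation, we may take $x=(e_1,z)$. The argument below is unaffected by changing the signs of $u$ and $\sigma_a$ together, or by reflecting $z$. We may therefore assume that $u(x)>0\ge I(x)$. Let
\[
D:=m\dist(z,\{a_1,\dots,a_k\})>0.
\]
Along a subsequence, $D$ either diverges or converges. We use the notation of Observation 1.

\medskip\noindent\textbf{Step 2: the case $D\to\infty$.}
Suppose first that $|z|\le1$. Let $\gamma(p):=\log g(z+p/m)-\log g(z)$. By \eqref{Psi}, for $|p|\le D/2$ we have $|\gamma'(p)|\le2/D$ and $|\gamma''(p)|\le C$. By \eqref{slope}, as long as $|N-z\eta|/R\le D/2$,
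\[
f:=\log\frac{u(x+Z_t)}{u(x)}=\frac m8\log\Big(1+\frac\eta m\Big)+\gamma\Big(\frac{N-z\eta}{1+\eta/m}\Big).
\]
On the event $\{|\eta|+|N|\le1\}$, it follows that
\[
\Big|f-\frac W8-\gamma'(0)(N-zW)\Big|\le C\big(|\eta-W|+\eta^2+N^2\big).
\]
By \eqref{mom} and Observation 2,
\[
|\E\sgn(u(x+Z_t)-u(x))|\le C\min\{1,\tau^\alpha\}.
\]
Moreover, for fixed $\tau$, the variable $f$ is defined with probability tending to one, and $f-(W+\tau/2)/8\to0$ in probability.

If $|z|>1$, the same conclusions hold with $\gamma=0$. In fact, on $\{|\eta|+|N|\le m/4\}$ the slope of $x+Z_t$ has the sign of $z$ and modulus at least $1/2$, so $g$ does not change. In both situations, dominated convergence gives
\[
m^{-s}I(x)\longrightarrow\int_0^\infty\E\sgn(W+\tau/2)\,d\omega(\tau)>0,
\]
which is a contradiction.

\medskip\noindent\textbf{Step 3: the case $D\to D_\infty\in[0,\infty)$.}
In this step, constants may also depend on $D_\infty$. We may assume that $D\le\Lambda/16$ and $\Lambda\le m$. Let $b$ be the slope $a_i$ closest to $z$. After a reflection, $z=b+D/m$, and then $u(x)=D$. Put $x_0:=(e_1,b)$. Stationarity at $x_0$ gives
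\[
m^{-s}I(x)=\int_0^\infty h\,d\omega(\tau),\qquad
h(\tau):=\E\big[\sgn(u(x+Z_t)-D)-\sigma_a(x_0+Z_t)\big].
\]
We will show that $|h|\le CD\min\{1,\sqrt\tau\}$, and that $h/D$ converges pointwise to a positive function. Dominated convergence then gives the desired contradiction.

\smallskip\noindent\emph{Large times.}
For fixed $Z_t'$, write $\sigma_a(x_0+Z_t)=\psi(N)$, so that $\sigma_a(x+Z_t)=\psi(N+D)$. Consider the events
\[
A:=\{0<u(x+Z_t)\le D\},\qquad B:=\{DR^{-\beta}\ge\Lambda/4\}.
\]
Then
\[
h=\E[\psi(N+D)-\psi(N)]-2\P(A).
\]
The first term is at most $D/\sqrt\tau$ in modulus. On $A\setminus B$, the slope of $x+Z_t$ is within $DR^{-\beta}/m$ of some $a_i$. Hence $N$ lies in a union of intervals of length $2DR^{1-\beta}$ whose centers are at least $\Lambda R$ apart. By \eqref{comb},
\begin{equation}\label{layer}
\P\big((A\setminus B)\cap\{|N|\ge p\}\,\big|\,R\big)\le CD\big(R^{1-\beta}\tau^{-1/2}+R^{-\beta}\big)e^{-p^2/(4\tau)}.
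\end{equation}
Also, $\P(B)\le4D/\Lambda$ by \eqref{super}. Taking $p=0$ in \eqref{layer} and using \eqref{super} again, we conclude that $|h|\le CD$ for $\tau\ge1$.

\smallskip\noindent\emph{Reduction to one sheet.}
By \eqref{slope}, the rescaled slope of $x+Z_t$ relative to $b$ is $v:=(D+N-b\eta)/R$. If $|v|\le\Lambda/4$, then $u(x+Z_t)=R^\beta v$. We define
\[
h_1(\tau):=\E\big[\sgn(R^\beta v-D)-\sgn(N-b\eta)\big],
\]
and claim that, for every fixed $T\geq1$,
\begin{equation}\label{one}
|h-h_1|\le C_T\,D\sqrt\tau/\Lambda\qquad\text{for }\tau\le T.
\end{equation}
Set $\tilde\psi(N):=\psi(N)-\sgn(N-b\eta)$ and $A':=\{0<R^\beta v\le D\}$. Then
\[
h-h_1=\E[\tilde\psi(N+D)-\tilde\psi(N)]-2\big(\P(A)-\P(A')\big).
\]
The event $M:=\{\max(|\eta|,|N|)\ge\Lambda/16\}$ has probability at most $C_T\tau^2/\Lambda^4$, by \eqref{mom}. Outside $M$ we have $R\ge15/16$ and $|p+N-b\eta|/R<\Lambda/4$ for all $p\in[0,D]$. Therefore $\tilde\psi(N+p)$ vanishes outside $M$, and
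\[
\big|\E[\tilde\psi(N+D)-\tilde\psi(N)]\big|
=\Big|\int_0^D\E\Big[\tilde\psi(N+p)\frac N\tau\Big]dp\Big|
\le\frac{2D\,\P(M)^{1/2}}{\sqrt\tau}\le\frac{C_TD\sqrt\tau}{\Lambda^2}.
\]

Next, $A$ and $A'$ agree outside $M$, and $A'\setminus B\subset A$. Thus
\[
A\triangle A'\subset B\cup\big((A\setminus B)\cap M\big).
\]
On $B$ we have $R^{-\beta}\ge4$, which forces $\eta\le-1$. By the Cauchy--Schwarz inequality and \eqref{super},
\[
\P(B)\le\frac{4D}\Lambda\,\E[R^{-\beta}\chi_B]\le\frac{4D}\Lambda\,\P(\eta\le-1)^{1/2}\le\frac{C_TD\sqrt\tau}\Lambda.
\]
We apply \eqref{layer} with $p=\Lambda/16$, and then with $p=0$ on the event $\{|\eta|\ge\Lambda/16\}$. Using Cauchy--Schwarz and \eqref{super} once more, we get
\[
\P\big((A\setminus B)\cap M\big)\le CD(1+\tau^{-1/2})\big(e^{-c\Lambda^2/\tau}+\P(M)^{1/2}\big)\le\frac{C_TD\sqrt\tau}{\Lambda^2}.
\]
This proves \eqref{one}.

\smallskip\noindent\emph{Small times.}
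Let $q:=1-R^{1-\beta}$. The sign of $R^\beta v-D$ is that of $N-b\eta+Dq$. Integrating first in $N$, we find
\begin{equation}\label{hone}
\frac{h_1}{D}=2\int_0^1\E\,\Phi_\lambda(\eta,q)\,d\lambda,\qquad
\Phi_\lambda(\eta,q):=\frac q{\sqrt\tau}\,\varphi\Big(\frac{\lambda Dq-b\eta}{\sqrt\tau}\Big).
\end{equation}
Put $\beta':=(\beta-1)/m$. Taylor's formula gives $|q-\beta'\eta|\le\eta^2\max\{1,R^{-\beta-1}\}$. Since $4(\beta+1)\le m-2$ for large $m$, estimates \eqref{mom} and \eqref{super} imply that $\|q-\beta'W\|_{L^2}\le C\tau$ for $\tau\le1$. The variable $\Phi_\lambda(W,\beta'W)$ is odd in $W$, so its mean is zero. Furthermore,
\[
|\Phi_\lambda(\eta,q)-\Phi_\lambda(W,\beta'W)|\le\frac{|q-\beta'W|}{\sqrt\tau}+\frac{|W|}\tau\big(D|q-\beta'W|+|\eta-W|\big).
\]
It follows that $|h_1|\le CD\sqrt\tau$ for $\tau\le1$. By \eqref{one}, the same bound holds for $h$.

\smallskip\noindent\emph{The limit.}
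Fix $\tau$. The pair $(\eta,q)$ converges in law to $(\eta_\infty,q_\infty(\eta_\infty))$, where $\eta_\infty:=W+\tau/2$ and $q_\infty(r):=1-e^{-r/8}$. The variables $q$ are bounded in $L^2$ by \eqref{super}, and $b\to0$. Hence \eqref{one} and \eqref{hone} give
\[
\frac hD\longrightarrow2\,\E\,\zeta(q_\infty(\eta_\infty)),\qquad
\zeta(q):=\frac1{\sqrt\tau}\int_0^q\varphi\Big(\frac{D_\infty r}{\sqrt\tau}\Big)dr.
\]
The function $\zeta$ is odd, and it is positive and concave on $(0,\infty)$. The density $\rho$ of $\eta_\infty$ satisfies $\rho(r)=e^r\rho(-r)$, and $q_\infty(-r)=-e^{r/8}q_\infty(r)$. Pairing $r$ with $-r$, we obtain
\begin{align*}
\E\,\zeta(q_\infty(\eta_\infty))
&=\int_0^\infty\big[e^r\zeta(q_\infty(r))-\zeta(e^{r/8}q_\infty(r))\big]\rho(-r)\,dr\\
&\ge\int_0^\infty(e^r-e^{r/8})\,\zeta(q_\infty(r))\,\rho(-r)\,dr>0.
\end{align*}
This completes Step 3 and proves \eqref{sign}.\hfill$\square$

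\subsection{Proof of Proposition \ref{stat}}

Let $G$ be as in Observation 4. For Borel sets $S,T\subset\R$, define $P(S):=\P(\xi(G)\in S)$ and
\[
\mathcal L(S,T):=\int_0^\infty\P\big(\xi(G)\in S,\ \xi(G+Z_t)\in T\big)\,d\omega(t),\qquad
\mathcal F(S):=\mathcal L(S,S^c).
\]
The form $\mathcal L$ is symmetric, because $(G,(G+Z_t)/\sqrt{1+t})$ is an exchangeable pair. In particular,
\[
\mathcal F(S\triangle T)\le\mathcal F(S)+\mathcal F(T).
\]
We write $\mathcal F(a)$ for the value of $\mathcal F$ on the set of slopes of $E_a$.

If $S$ is an interval, \eqref{cross} gives
\begin{equation}\label{remove}
\mathcal F(S)\le\int_0^\infty\min\{P(S),\sqrt t\}\,d\omega\le CP(S)^{1-s},\qquad P(S)\le\sqrt m\,|S|.
\end{equation}
The second bound follows by conditioning on the first $m$ coordinates of $G$. Thus $\mathcal F(a)$ is continuous, and it attains a maximum $\mathcal F_k$ on the set $-\varepsilon\le a_1\le\dots\le a_k\le\varepsilon$. We put $\mathcal F_0:=0$. From now on, $m$ is large and in particular $m^{-1/2}\le\varepsilon$.

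\medskip\noindent\textbf{Step 1: inserting two sheets.}
We claim that
\begin{equation}\label{insert}
\mathcal F_k\ge\mathcal F_{k-2}+ck^{s-1}\qquad\text{for all }k\ge2.
\end{equation}
Take a maximizer for $\mathcal F_{k-2}$. The interval $(0,m^{-1/2})$ contains an open interval $S_0$ of length $\ell_0:=1/(k\sqrt m)$ in which there are no slopes. Let $S$ be the concentric interval of length $\ell:=\theta\ell_0$, with $\theta\le1/2$ to be chosen. If we switch the phase of $S$, the change in $\mathcal F$ is at least
\[
\mathcal F(S)-2\mathcal L(S,S_0^c).
\]
Let $\lambda(S):=\E[|G''|^{-s}\chi_S(\xi(G))]$, where $G''$ is the projection of $G$ on $\R^m$. By homogeneity, $\lambda$ is a measure such that
\[
\mathcal L(S,T)=\int_S\int_0^\infty\P(\xi_t\in T)\,d\omega(t)\,d\lambda(\xi),\qquad
\xi_t:=\xi((e_1,\xi)+Z_t).
\]
Fix $\xi\in S$. For $t\in[\ell^2,2\ell^2]$, conditioning on $R$ gives
\[
\P(\xi_t\in S)\le\frac{\ell\,\E R}{\sqrt{2\pi t}}\le\sqrt{\frac{1+mt}{2\pi}}\le\sqrt{\frac3{2\pi}}<1.
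\]
Hence $\mathcal F(S)\ge c\ell^{-s}\lambda(S)$.

On the other hand, $\xi^2\le1/m$, $\E(R-1)^2\le mt$ and $\P(R<1/2)\le4t$. By \eqref{slope} and Chebyshev's inequality,
\[
\P(\xi_t\notin S_0)\le\P(|\xi_t-\xi|\ge\ell_0/4)\le Ct/\ell_0^2.
\]
Hence $\mathcal L(S,S_0^c)\le C\ell_0^{-s}\lambda(S)$. If $\theta=\theta(s)$ is small enough, the gain is therefore at least $c\ell_0^{-s}\lambda(S)$.

Finally, restricting to the event $\sqrt m/2\le|G''|\le2\sqrt m$ shows that $\lambda(S)\ge c\ell\,m^{(1-s)/2}$. The gain is thus at least $c(\ell_0\sqrt m)^{1-s}=ck^{s-1}$, which proves \eqref{insert}.

\medskip\noindent\textbf{Step 2: separation and area.}
Let $a$ be a maximizer for $\mathcal F_k$, with $2\le k\le\sqrt m$. Deleting two consecutive slopes switches the phase of $S=(a_i,a_{i+1})$. Therefore
\[
\mathcal F_k\le\mathcal F_{k-2}+\mathcal F(S).
\]
Comparing with \eqref{remove} and \eqref{insert}, we find
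\begin{equation}\label{gap}
P((a_i,a_{i+1}))\ge\frac ck,\qquad a_{i+1}-a_i\ge\frac c{k\sqrt m}.
\end{equation}
Iterating \eqref{insert} gives $\mathcal F_k\ge ck^s$. Since $\Theta(E_a)=\sum_i(1+a_i^2)^{-(m-1)/2}$, estimate \eqref{cross} gives
\[
\mathcal F_k\le\int_0^\infty\min\{1,\Theta(E_a)\sqrt t\}\,d\omega\le C\,\Theta(E_a)^s.
\]
We conclude that $\Theta(E_a)\ge ck$.

\medskip\noindent\textbf{Step 3: stationarity.}
For fixed $t$, the integrand in the definition of $\mathcal F(a)$ equals $\frac14(1-\E[\sigma_a(G)\sigma_a(G+Z_t)])$. When the slopes are distinct, its derivative with respect to $a_i$ is
\[
(-1)^{k-i}\,\E\Big[|G''|\,\varphi(a_i|G''|)\,h_i(t/|G''|^2)\Big],\qquad
h_i(t):=\E\,\sigma_a((e_1,a_i)+Z_t).
\]
For fixed $n$, Observation 2 bounds this by a multiple of $\min\{1,t^\alpha\}$, locally uniformly in $a$. We may thus differentiate under the integral, and obtain
\begin{equation}\label{first}
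\partial_{a_i}\mathcal F(a)=(-1)^{k-i}\,\E\big[|G''|^{1-s}\varphi(a_i|G''|)\big]\,V_i(a).
\end{equation}
By \eqref{gap}, it only remains to show that $-\varepsilon<a_1$ and $a_k<\varepsilon$. By reflection, it is enough to exclude $a_k=\varepsilon$.

Suppose that $a_k=\varepsilon$. Since $\E\,\xi(G)^2=1/(m-2)$, we have $P((\varepsilon/2,\infty))\le C/(\varepsilon^2m)$. As $k\le\sqrt m$, the first inequality in \eqref{gap} forces $a_{k-1}\le\varepsilon/2$ for large $m$. By \eqref{slope}, on the event $\{|\eta|+|N|\le\varepsilon m/4\}$ we then have
\[
\sigma_a((e_1,\varepsilon)+Z_t)=\sgn(N-\varepsilon\eta).
\]
Observations 1 and 2 allow us to use dominated convergence. Along any sequence of such configurations with $m\to\infty$,
\[
m^{-s}V_k(a)\longrightarrow\int_0^\infty\E\sgn\big(N-\varepsilon W-\varepsilon\tau/2\big)\,d\omega(\tau)<0.
\]
For $m\ge m_0(s,\varepsilon)$, formula \eqref{first} now shows that decreasing $a_k$ increases $\mathcal F$. This contradicts maximality. The maximum is therefore interior, and all the $V_i(a)$ vanish.\hfill$\square$

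\subsection{Proof of Theorem \ref{main}}

Take $\varepsilon$ and $\Lambda$ from Proposition \ref{crit}. If the constant in the theorem is small enough, the condition $2\le k\le c\sqrt n$ implies that $m\ge m_0(s,\varepsilon)$ and $k\le\sqrt m$. It also implies that the separation given by Proposition \ref{stat} is at least $\Lambda/m$. The cone of Proposition \ref{stat} then satisfies the hypotheses of Proposition \ref{crit}.\hfill$\square$

\subsection{Proof of Theorem \ref{area}}

In this proof all constants are absolute. Let $\Gamma:=\Sigma\cap S^{n-1}$ and $b:=(n-2-s)/2$. For $x\in\Gamma$ and $x'\in\Sigma$, we write
\[
R:=|x'|,\qquad w:=\nu(x)\cdot\nu(x'),\qquad K:=|x-x'|^{-n-s}.
\]
We denote by $\langle f\rangle$ the integral of $f$ over $x'\in\Sigma$, averaged over $x\in\Gamma$.

\medskip\noindent\textbf{Step 1: the Hardy test function.}
Use \eqref{stab} with $\phi(x)=|x|^{-b}\chi(L^{-1}\log|x|)$, where $\chi\in C_c^\infty(\R)$ and $\int\chi^2=1$. The terms quadratic in the differences of the cutoff are $O(1/L)$, because $\langle R^{-2b}(\log R)^2K\rangle<\infty$. Dividing by $L$ and letting $L\to\infty$, we get
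\[
\langle(1-w)K\rangle\le\tfrac12\langle(1-R^{-b})^2K\rangle.
\]
The substitution $R\mapsto1/R$ multiplies the measure $KR^{n-2}dR$ by $R^{-2b}$ and leaves $w$ unchanged. It follows that
\[
\langle\chi_{\{R>1\}}(1+R^{-2b})(1-w)K\rangle\le\langle\varpi K\rangle,\qquad\varpi:=(1-R^{-b})_+^2.
\]
For $R>1$ we have $1+R^{-2b}=2R^{-b}+\varpi$. Using \eqref{heat}, we can therefore rewrite this inequality as
\begin{equation}\label{hardy}
2\int_0^\infty\big\langle\chi_{\{R>1\}}R^{-b}(1-w)\,p_t\big\rangle\,d\omega
\le\int_0^\infty\langle\varpi\,w\,p_t\rangle\,d\omega,
\end{equation}
where $p_t$ stands for $p_t(x-x')$.

\medskip\noindent\textbf{Step 2: terms containing $w$.}
Fix $x\in\Gamma$, and slice $\Sigma$ by the lines parallel to $\nu(x)$. On almost every line, the signs of $w$ at consecutive crossings alternate. By the area formula, $|\int_\Sigma fw|$ is thus at most the integral over the lines of the total variation of $f$. Parametrize each line by $r=x'\cdot\nu(x)$, and recall that $x\cdot\nu(x)=0$. Along the line, $p_t$ decreases and $R$ increases with $|r|$.

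For $f=\varpi p_t$, an integration by parts bounds the variation by $2\int\varpi|\partial_rp_t|\,dr$. Hence
\[
|\langle\varpi wp_t\rangle|\le\frac2t\,\sup_{x\in\Gamma}\E\big[|Z_t\cdot\nu(x)|\,\varpi(|x+Z_t|)\big]\le Ct^{-1/2}\min\{1,n^2t\}.
\]
Here we used $\varpi\le\min\{1,b^2(R-1)^2\}$, together with \eqref{mom} in dimension $n$ in place of $m$. The right side of \eqref{hardy} is therefore at most $Cn^{1+s}/(1-s)$.

For $f=\chi_{\{R>1\}}R^{-b}p_t$, the variation on each line is at most four times the maximum of $p_t$ on that line. This gives
\begin{equation}\label{signed}
\big|\langle\chi_{\{R>1\}}R^{-b}w\,p_t\rangle\big|\le2t^{-1/2}.
\end{equation}

\medskip\noindent\textbf{Step 3: the remaining term.}
For fixed $R$ and $t$, the kernel $p_t(x-R\theta)$ on $S^{n-1}\times S^{n-1}$ is a multiple of $e^{Rx\cdot\theta/t}$, so it is positive definite. Its average over $\Gamma\times\Gamma$ is therefore at least its average over the sphere. Set $A:=\HH^{n-2}(\Gamma)/\HH^{n-1}(S^{n-1})$. Integrating in $R$, we obtain, for any unit vector $x$,
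\[
\langle\chi_{\{R>1\}}R^{-b}p_t\rangle\ge A\;\E\big[|x+Z_t|^{-b-1}\chi_{\{|x+Z_t|>1\}}\big].
\]
Let $t\in[n^{-2},2n^{-2}]$. By \eqref{Rsq} in dimension $n$, we have $1<|x+Z_t|^2\le1+C/n$ with probability at least $1/4$. Since $b+1\le n/2$, the last expectation is bounded below by a positive constant.

The integrand on the left of \eqref{hardy} is nonnegative, so we may keep only these values of $t$. They form a set of $\omega$-measure comparable to $n^s$. Together with \eqref{signed}, this yields
\[
cA-2n\le\frac{Cn}{1-s}.
\]
Finally, $\HH^{n-1}(S^{n-1})\le Cn^{-1/2}\HH^{n-2}(S^{n-2})$, so $\Theta(E)\le CA/\sqrt n$. The theorem follows.\hfill$\square$

\subsection{Proof of Corollary \ref{sharp}}

The upper bound is Theorem \ref{area}. For the lower bound, apply Theorem \ref{main} with the largest admissible $k$. In the finitely many dimensions where no $k$ is admissible, use a half-space and decrease $c(s)$.\hfill$\square$

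\subsection{Proof of Corollary \ref{entire}}

We perturb the cone to one side, following the idea of Hardt and Simon \cite{HS}. We use the existence, compactness and density estimates for minimizers from \cite[Sections 3 and 4]{CRS}. We also use the strict maximum principle of \cite{DSV}: if $F\subset E$ are minimizers in an open set, and their boundaries share a point of that set, then $F=E$. The common point is allowed to be singular.

Let $E=E_a$ be given by Theorem \ref{main} with $k=2J-2$. The open set $E$ has $J$ connected components. Fix $p\in E$ with $|p|=2$. For large $j$, let $F_j$ be a minimizer in $B_1$ with exterior datum $E\setminus B_{1/j}(p)$. We have
\[
\Per(F_j\cap E;B_1)+\Per(F_j\cup E;B_1)\le\Per(F_j;B_1)+\Per(E;B_1).
\]
Outside $B_1$, the set $F_j\cap E$ agrees with $F_j$ and the set $F_j\cup E$ agrees with $E$. Hence $F_j\cup E$ is a minimizer with the exterior datum of $E$, and uniqueness gives $F_j\subset E$.

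Since $F_j\ne E$, the maximum principle shows that $r_j:=\dist(0,\partial F_j)>0$. The ball $B_{r_j}$ is not contained in $E$, so it is disjoint from $F_j$. By compactness and uniqueness, $F_j\to E$ in $L^1(B_1)$, and therefore $r_j\to0$.

A subsequence of $F_j/r_j$ converges to an entire minimizer $F\subset E\setminus B_1$. By the density estimates, $\partial F$ meets $\partial B_1$. The maximum principle gives $\partial F\cap\partial E=\emptyset$, so $\partial F\subset E$.

Any limit of $F/r$ as $r\to\infty$ is an entire minimizer contained in $E$. By the density estimates, its boundary contains the origin, so it equals $E$ by the maximum principle. Consequently, $F$ meets every component of $E$. It contains none of them, because it is disjoint from $B_1$. Each of the $J$ components of $E$ thus contains a point of $\partial F$. Since $\partial F\subset E$, the boundary of $F$ has at least $J$ components.\hfill$\square$

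\end{document}
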